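# Only finitely many totally real fields have a spinor regular ternary lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, up to similarity, there are only finitely many positive definite spinor regular ternary quadratic lattices over all totally real number fields taken together. In particular, only finitely many totally real fields admit a regular ternary lattice, and Kitaoka's conjecture on universal ternary forms holds without the assumption that the form is classical. The proof is unconditional.

## 1. Introduction

Let $K$ be a totally real number field with ring of integers $\mathfrak o$. A *ternary lattice* is a finitely generated $\mathfrak o$-module $L$ spanning a totally positive definite quadratic space $(V,Q)$ of dimension 3 over $K$. It need not be free. Two lattices are *similar* if they become isometric after one of the forms is multiplied by a totally positive constant.

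The lattice $L$ is *regular* if it represents every element represented by its genus. It is *spinor regular* if it represents every element represented by its spinor genus. It is *universal* if $Q(L\setminus\{0\})$ is the set of all totally positive integers of $K$. Universal lattices are regular, and regular lattices are spinor regular.

### Previous results

Over $\mathbb Q$, there are finitely many similarity classes of regular ternary lattices (Watson [W]) and of spinor regular ones (Benham–Earnest–Hsia–Hung [BEHH]; effectively, Chan–Earnest [CE]). Jagy, Kaplansky and Schiemann [JKS] listed the 913 candidates for regular forms. Earnest and Haensch [EH] proved that exactly 29 forms are spinor regular but not regular.

Over other fields the best known results are as follows.

* Over each *fixed* $K$ there are finitely many similarity classes of regular ternary lattices (Chan–Icaza [CI]).
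* Only finitely many $K$ have a ternary lattice of *class number one* (Pfeuffer [P]). Kirschmer and Lorch [KL] determined these lattices.
* In each *fixed degree*, only finitely many $K$ have a universal ternary form (Kala–Yatsyna [KY]).
* Only $\mathbb Q(\sqrt2)$, $\mathbb Q(\sqrt3)$ and $\mathbb Q(\sqrt5)$ have a universal ternary form that is *classical*, meaning that its cross coefficients are even. This recent theorem of Kala, Kominers, Oller and Yatsyna [KKOY] settles Kitaoka's conjecture for classical forms.

The nonclassical case of Kitaoka's conjecture is stated as open in [KKOY]. Kala and Park [KP] record as open the more general question of whether only finitely many $K$ have a regular ternary lattice. He [He] raises an intermediate conjecture for ADC lattices, which are the integral lattices representing every integer represented by $V$.

### The new result

Let $\operatorname{ex}(L)$ be the number of classes in $K^\times/K^{\times2}$ that contain an element represented by the spinor genus of $L$ but not by $L$. Thus $L$ is spinor regular exactly when $\operatorname{ex}(L)=0$.

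**Theorem 1.** *Let $k\ge0$. Only finitely many totally real number fields, of all degrees together, have a ternary lattice $L$ with $\operatorname{ex}(L)\le k$. Over each of them there are only finitely many similarity classes of such lattices.*

The case $k=0$ answers all three questions.

**Corollary.** *Over all totally real number fields together, there are only finitely many similarity classes of ternary lattices that are spinor regular, regular, ADC or universal. In particular, only finitely many totally real fields admit a universal ternary lattice, classical or not, free or not.*

No ineffective estimate is used, but we do not compute the bounds or list the fields.

### Method

Let $K$ have degree $d$ and discriminant $\Delta$. After a reduction by Watson transformations, we compare the number of vectors of $L$ with the number of elements that $L$ must represent. We count both modulo units, up to norm about $\Delta^2$. At this scale the powers of $\Delta$ cancel in the functional equation of the Epstein zeta function of $L$.

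What remains is a sum over lines in the dual lattice, divided by the regulator of $K$. A determinant argument bounds the number of these lines independently of $\Delta$. The outcome is, roughly, that $2^dR\le(6.9+o(1))^d$, where $R$ is the regulator. This is incompatible with Zimmert's bound [Z], which gives $2^dR\ge(7.12\ldots-o(1))^d$.

## 2. Notation and reduction

Write $N$ for the absolute norm, $\mathfrak d$ for the different, $U$ for the unit group and $U^+$ for the totally positive units. With $\gamma$ denoting Euler's constant, put
$$\rho=2^{d-1}R,\qquad \varepsilon=\frac1{100\sqrt d},\qquad \sigma=1+\varepsilon,\qquad \beta=4e^\gamma=7.124\ldots$$

We fix $k$. Unless stated otherwise, constants $C$ and implied constants depend only on $k$. We write
$$A\lesssim B\quad\text{if}\quad A\le e^{Cd^{2/3}}B,$$
and $A\approx B$ if $A\lesssim B\lesssim A$. Fixed powers of $d$ and of $e^{1/\varepsilon}$ are $\approx1$. Also $\phi(u+O(\varepsilon))^d\approx\phi(u)^d$ for fixed $u$ and a fixed smooth positive function $\phi$.

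The Mellin transform of $W$ is $\widetilde W(s)=\int_0^\infty W(x)x^{s-1}dx$. All zeta functions below have finite order, and our contour shifts are justified by the Phragmén–Lindelöf principle.

Let $B(v,w)=Q(v+w)-Q(v)-Q(w)$, and let $\mathfrak n$ be the fractional ideal generated by $Q(L)$. The elements $\frac12\det(B(v_i,v_j))$ with $v_1,v_2,v_3\in L$ generate an ideal $\mathfrak D\mathfrak n^3$, where $\mathfrak D$ is integral. Put
$$D=N\mathfrak D,\qquad \|\alpha\|=N(\alpha\mathfrak n^{-1}).$$

For a prime $\mathfrak p$, let $\nu$ generate $\mathfrak n_{\mathfrak p}$. We say that $\mathfrak p$ has

* *type H* if the form $\nu^{-1}Q$ on $L_{\mathfrak p}$ is equivalent to $xy+cz^2$;
* *type A* if it is equivalent to $n(x,y)+cz^2$, where $n$ is the norm form of the unramified quadratic extension and $\operatorname{ord}_{\mathfrak p}c=1$.

In type H, $L_{\mathfrak p}$ represents all of $\mathfrak n_{\mathfrak p}$. In type A, it represents every $\alpha\in\mathfrak n_{\mathfrak p}$ for which $\alpha/\nu$ has even order, and $\mathfrak p\mid\mathfrak D$. We call $L$ *reduced* if every prime has type H or A.

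The next lemma is a form of Watson's transformation; compare [W, CE, CI].

**Lemma 2.** *Suppose $\mathfrak p$ does not have type H. Then $L'=\{v\in L:Q(v)\in\mathfrak{pn}\}$ is a lattice, it agrees with $L$ away from $\mathfrak p$, and $\operatorname{ex}(L')\le\operatorname{ex}(L)$. If $\mathfrak p$ does not have type A either, then $\mathfrak D(L')$ properly divides $\mathfrak D(L)$. If $\mathfrak p$ has type A, then $\operatorname{ex}(\mathfrak pL)\le\operatorname{ex}(L)$.*

*Proof.* By Hensel's lemma, a nonsingular zero of $\nu^{-1}Q$ on $L/\mathfrak pL$ would split off a hyperbolic plane. So all zeros lie in the radical of the bilinear form, and they form a subspace. The quotient is anisotropic, of dimension $j\in\{1,2\}$.

Hence $L'$ is a lattice of index $\mathfrak p^j$ containing $\mathfrak pL$. We have $\mathfrak n(L')=\mathfrak p^a\mathfrak n$ with $a\in\{1,2\}$, and
$$\mathfrak D(L')=\mathfrak p^{2j-3a}\mathfrak D(L).\tag{1}$$
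If $j=2$, then $\nu^{-1}Q\cong n(x,y)+cz^2$ with $c\in\mathfrak p$. The exponent in (1) is negative unless $(j,a)=(2,1)$, which is exactly type A. In type A we have $\mathfrak pL=\{v\in L:Q(v)\in\mathfrak p^2\mathfrak n\}$.

Finally, consider any lattice of the form $L''=\{v\in L:Q(v)\in\mathfrak b\}$, with $\mathfrak b$ a fractional ideal. Every lattice in its spinor genus has values in $\mathfrak b$ and is contained in a lattice in the spinor genus of $L$. Since $Q(L'')=Q(L)\cap\mathfrak b$, it follows that $\operatorname{ex}(L'')\le\operatorname{ex}(L)$. ∎

In particular, primes not dividing $\mathfrak D$ have type H. Also, every lattice can be replaced by a reduced one without increasing $\operatorname{ex}$.

**Lemma 3.** *Let $\alpha$ be totally positive and represented by every $L_{\mathfrak p}$. Suppose that there is a prime of type A, or a prime of type H at which $\alpha\mathfrak n^{-1}\mathfrak D$ has odd order. Then the spinor genus of $L$ represents $\alpha$.*

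*Proof.* We use the standard necessary condition for spinor exceptions [Kn, SP]. If the genus represents $\alpha$ but some spinor genus in it does not, then for every $\mathfrak p$ all spinor norms of rotations of $L_{\mathfrak p}$ are norms from $K_{\mathfrak p}(\sqrt{-\alpha\,dV})$. Here $dV$ is the determinant of a diagonalization of $Q$.

In type H the spinor norms include all units. So the extension is unramified, and $\alpha\,dV$ has even order. Equivalently, $\alpha\mathfrak n^{-1}\mathfrak D$ has even order.

In type A we have $L_{\mathfrak p}=\{v\in V_{\mathfrak p}:Q(v)\in\mathfrak n_{\mathfrak p}\}$. So every rotation preserves $L_{\mathfrak p}$, and the spinor norms fill $K_{\mathfrak p}^\times$ [O, 91:6]. Then $-\alpha\,dV$ is a square, and the orthogonal complement of a vector representing $\alpha$ is hyperbolic. But $V_{\mathfrak p}$ is anisotropic. ∎

## 3. Bounding the lattice in terms of the field

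**Lemma 4.** *Let $\mathfrak b$ be a fractional ideal, $a\in\mathfrak b$, $\mathfrak m$ an integral ideal, and $\mathcal P$ a set of $\omega$ primes not dividing $\mathfrak m$. There is a nonzero $\alpha\in a+\mathfrak{mb}$, with any prescribed signs, such that $\alpha\notin\mathfrak{pb}$ for all $\mathfrak p\in\mathcal P$ and*
$$N(\alpha\mathfrak b^{-1})\le(28d)^d\,4^\omega\Delta\,N\mathfrak m .$$

*Proof.* Let $\phi$ be the $(d+1)$-fold additive convolution of $1_{[1,2]}$. Put $\Phi(x)=\prod_i\phi(\pm x_i/J)$ on $\mathbb R^d$, with the prescribed signs. Then $|\widehat\Phi(\xi)|\le J^d\min(1,|J\xi|_\infty^{-d-1})$.

For a fractional ideal $\mathfrak c$, the nonzero points of the trace dual have sup norm at least $(\Delta N\mathfrak c)^{-1/d}$. So at most $(3t)^d\Delta N\mathfrak c$ of them have sup norm at most $t$. By Poisson summation, the sum of $\Phi$ over any coset of $\mathfrak c$ differs from $J^d/(\sqrt\Delta N\mathfrak c)$ by at most $(d+1)3^d\sqrt\Delta\le6^d\sqrt\Delta$.

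By inclusion–exclusion, the sum of $\Phi$ over the elements satisfying the conditions at the finite primes is at least
$$\frac{2^{-\omega}J^d}{\sqrt\Delta\,N(\mathfrak{mb})}-2^\omega6^d\sqrt\Delta .$$
This is positive for $J^d=7^d4^\omega\Delta N(\mathfrak{mb})$. On the support of $\Phi$ we have $|x_i|\le4dJ$. ∎

**Proposition 5.** *Let $\operatorname{ex}(L)\le k$. Let $S$ be a set of primes dividing $\mathfrak D$ such that, for $\mathfrak p\notin S$, the lattice $L_{\mathfrak p}$ represents every generator of $\mathfrak n_{\mathfrak p}$. Put $\mathfrak m=\prod_{\mathfrak p\in S}\mathfrak p^{1+\operatorname{ord}_{\mathfrak p}4}$. Then*
$$\log D\ll d\log 2d+\log\Delta+\log N\mathfrak m .$$
*If $L$ is reduced, one may take $S=\emptyset$.*

*Proof.* Let $\omega$ be the number of primes dividing $\mathfrak D$, and put $\Omega=(2d)^d2^\omega\Delta$. Choose distinct primes $\mathfrak q_1,\mathfrak r_0,\dots,\mathfrak r_k$ not dividing $\mathfrak D$, each lying above one of the first $\omega+k+2$ rational primes. Their norms are at most $(\omega+k+2)^{2d}\le\Omega^{O(1)}$. Put $\mathfrak r=\mathfrak r_0\cdots\mathfrak r_k$.

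*Claim.* For every prime $\mathfrak q\nmid\mathfrak{Dr}$ and $t\in\{0,1\}$, the lattice $L$ represents some $\alpha$ with
$$\operatorname{ord}_{\mathfrak q}(\alpha\mathfrak n^{-1})=t,\qquad \|\alpha\|\le\Omega^{O(1)}N\mathfrak m\,(N\mathfrak q)^2 .$$

To see this, choose $a\in Q(L)$ generating $\mathfrak n_{\mathfrak p}$ for all $\mathfrak p\in S$. For each $0\le j\le k$, Lemma 4 gives a totally positive $\alpha\equiv a\pmod{\mathfrak{mn}}$ of the stated size such that $\alpha\mathfrak n^{-1}$ has order $t$ at $\mathfrak q$, has order $1$ at $\mathfrak r_j$, and is coprime to $\mathfrak{Dr}/\mathfrak r_j$. This element is locally represented; at the primes of $S$ this follows from the local square theorem. By Lemma 3 at $\mathfrak r_j$, it is represented by the spinor genus. These $k+1$ elements lie in distinct square classes, so $L$ represents one of them. This proves the claim.

Apply the claim to $\mathfrak q_1$ with $t=0$ and $t=1$. We get independent vectors $v_1,v_2\in L$ with values $\alpha_1,\alpha_2$. The element $c=B(v_1,v_2)^2-4\alpha_1\alpha_2$ is totally negative, the ideal $\mathfrak c=c\mathfrak n^{-2}$ is integral, and
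$$N\mathfrak c\le4^d\|\alpha_1\|\|\alpha_2\|\le\Omega^{O(1)}(N\mathfrak m)^2.\tag{2}$$

Let $\mathfrak c'$ be $\mathfrak c$ divided by its largest square factor supported on $S$. By Lemma 4 there is an integer $\xi\equiv1\pmod{8\mathfrak c'}$ that is coprime to $\mathfrak{Dr}$, is negative at exactly one real place, and has $|N\xi|\le\Omega^{O(1)}N\mathfrak c'$.

By Hilbert reciprocity, $(\xi,c)_{\mathfrak q}=-1$ for some finite prime $\mathfrak q$. As $\xi$ is a local square at the primes dividing $2\mathfrak c'$, we have $\mathfrak q\nmid2\mathfrak c'$. Thus $c$ has even order at $\mathfrak q$. It follows that $\mathfrak q\mid\xi$ and that $c$ is not a square in $K_{\mathfrak q}$. In particular $\mathfrak q\nmid2\mathfrak{Drc}$.

Therefore $\nu^{-1}Q$ is anisotropic modulo $\mathfrak q$ on $\mathfrak o_{\mathfrak q}v_1+\mathfrak o_{\mathfrak q}v_2$, where $\nu$ generates $\mathfrak n_{\mathfrak q}$. So its nonzero values on $Kv_1+Kv_2$ have even order at $\mathfrak q$. The claim for $\mathfrak q$ and $t=1$ now gives $v_3\in L$ outside this plane. By Hadamard's inequality,
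$$D\le4^d\prod_{i=1}^3\|Q(v_i)\|\le\Omega^{O(1)}(N\mathfrak m)^3(N\mathfrak c')^2.\tag{3}$$

By (2) and (3), $\log D\le C(d\log2d+\log\Delta+\log N\mathfrak m+\omega)$. For every $z\ge2$ we have $\omega\le dz+\log D/\log z$. Taking $z$ to be a large constant finishes the proof. ∎

**Corollary 6.** *Over a fixed $K$ there are finitely many similarity classes of ternary lattices with $\operatorname{ex}(L)\le k$.*

*Proof.* In this proof constants may depend on $K$. We first bound $q=N\mathfrak p$ for a nondyadic prime $\mathfrak p\mid\mathfrak D$.

Apply Lemma 2 at the other primes until they all have type H or A. Then apply it at $\mathfrak p$, stopping when the lattice is reduced or when one more step would remove $\mathfrak p$ from $\mathfrak D$. If the resulting lattice is reduced, or has $j=2$ in (1), Proposition 5 applies with $S=\emptyset$ and gives $q\le D\ll1$.

Otherwise $j=1$, so $\nu^{-1}Q\cong\langle u,b_1,b_2\rangle$ with $b_1,b_2\in\mathfrak p$. Since $3a-2=\operatorname{ord}_{\mathfrak p}\mathfrak D\ge2$, we have $a=2$, and hence $b_1,b_2\in\mathfrak p^2$. One more step gives a reduced lattice, whose $D$ is bounded, so $\Omega\ll1$. Now follow the proof of Proposition 5 with $S=\{\mathfrak p\}$. We have $\mathfrak p^2\mid\mathfrak c$, so (2) gives $N\mathfrak c'\ll1$. Then (3) gives $q^4\le D\ll q^3$, and again $q\ll1$.

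Thus the primes dividing $\mathfrak D$ for the original lattice lie in a fixed finite set. Proposition 5, with $S$ the set of all primes dividing $\mathfrak D$, now bounds $D$. After scaling, $\mathfrak n$ belongs to a fixed set of representatives of the narrow ideal classes, all contained in $2\mathfrak o$. There are finitely many isometry classes with integral scale and given volume [O, 103:4–103:5]. ∎

It remains to bound $\Delta$.

## 4. Partial zeta functions and regulators

Let $\zeta(s,\mathcal C)$ be the partial zeta function of an ideal class $\mathcal C$. The following lemma is Zimmert's regulator inequality [Z], with the zeta factors retained. We include the argument, which is his.

**Lemma 7.** *If $f$ is an average of functions $\zeta(s,\mathcal C)$, then*
$$f(\sigma)\lesssim\rho\,\beta^{-d}\exp\big(\sigma f'(\sigma)/f(\sigma)\big).$$

*Proof.* Put $A=(\Delta/\pi^d)^{1/2}$. By Hecke's theorem, the only poles of $\Lambda(s)=A^s\Gamma(s/2)^df(s)$ are simple poles at $1$ and $0$, with residues $\rho$ and $-\rho$. Moreover $\Lambda(1-s)=A^s\Gamma(s/2)^dg(s)$, where $g$ is another such average.

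For $y>0$ let
$$\Psi(z)=\frac{\varepsilon-z}{\varepsilon+z}\left(\frac{\Gamma((\sigma-z)/2)}{\Gamma((\sigma+z)/2)}\right)^d f(\sigma-z)\,y^z .$$
Then $|\Psi(it)|\le\Psi(0)=f(\sigma)$ for real $t$. The only pole in $\Re z\ge0$ is a simple pole at $z=\sigma$, with residue $-\rho y^\sigma\Gamma(\sigma)^{-d}/(1+2\varepsilon)$.

With $s=z-\varepsilon$, the functional equation gives
$$-\frac{\Psi(z)}{z^2}=\frac{A^{2s-1}y^{s+\varepsilon}g(s)}{(s+\varepsilon)^2}\Big(1+\frac1{s+2\varepsilon}\Big)\frac{\Gamma(\frac s2+1)}{\Gamma(\frac s2+\frac32+\varepsilon)}\left(\frac{\Gamma(\frac s2)}{\Gamma(\frac s2+\frac12+\varepsilon)}\right)^{d-1}.$$
For $\Re s>1$, each factor on the right is the Mellin transform of a nonnegative measure. Hence
$$I:=\frac1{2\pi i}\int_{\Re z=3}\frac{\Psi(z)}{z^2}\,dz\le0 .$$

Move the contour to the imaginary axis, indented to the right at $0$. The integral of $\Psi(0)/z^2$ along this path vanishes. Subtracting it, we get
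$$I=-\frac{\rho y^\sigma\Gamma(\sigma)^{-d}}{(1+2\varepsilon)\sigma^2}+\frac{\Psi'(0)}2+\frac1{2\pi}\int_{\mathbb R}\frac{\Psi(0)-\Re\Psi(it)}{t^2}\,dt .$$
The last integral is nonnegative, so $\Psi'(0)\le2\rho y^\sigma\Gamma(\sigma)^{-d}$.

With $\psi=\Gamma'/\Gamma$, choose
$$\log y=1+2/\varepsilon+d\,\psi(\sigma/2)+f'(\sigma)/f(\sigma).$$
Then $\Psi'(0)=f(\sigma)$. Since $e^{\psi(1/2)}=1/\beta$, the lemma follows. ∎

For a subgroup $\mathcal H$ of the class group, put
$$F_{\mathcal H}=\max_{\mathcal C}\frac1{\rho|\mathcal H|}\sum_{\mathcal C'\in\mathcal H}\zeta(\sigma,\mathcal{CC}').$$
Let $\mathcal P$ be a finite set of primes whose classes lie in $\mathcal H$. The average of the partial zeta functions over a coset of $\mathcal H$ is $\prod_{\mathcal P}(1-N\mathfrak p^{-s})^{-1}$ times a Dirichlet series with nonnegative coefficients. So Lemma 7 gives
$$F_{\mathcal H}\lesssim\beta^{-d}\exp\Big(-\sum_{\mathfrak p\in\mathcal P}\frac{\log N\mathfrak p}{N\mathfrak p^\sigma-1}\Big).\tag{4}$$

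Let $n_q\le d$ be the number of primes of norm $q$. We also have
$$\rho\gtrsim\beta^d,\qquad \Delta\gtrsim\beta^{2d}4^{n_2}3^{n_3},\qquad \zeta_K(\sigma)\lesssim\beta^{-d}\Delta^{1/2-\varepsilon}.\tag{5}$$

The first bound is Lemma 7 for the principal class. The other two are immediate if $\Delta\ge(100d)^{3d}$, because $\zeta_K(\sigma)\le\zeta(\sigma)^d\le(101\sqrt d)^d$.

Otherwise $\Delta^\varepsilon\approx1$. Hecke's integral representation gives $\Lambda(\sigma)\ge\rho/(\sigma\varepsilon)$, so $f(\sigma)\gtrsim\rho\Delta^{-1/2}$. Lemma 7 for the average over all classes then yields
$$\prod_{\mathfrak p}\exp\Big(\frac{\log N\mathfrak p^\sigma}{N\mathfrak p^\sigma-1}\Big)\lesssim\beta^{-d}\Delta^{1/2}.$$
The left side is $\gtrsim2^{n_2}3^{n_3/2}$. It is also at least $\zeta_K(\sigma)$, since $\frac{\log u}{u-1}\ge-\log(1-\frac1u)$ for $u\ge2$. This proves (5).

For very large discriminants we use a crude form of the Remak–Silverman bound [S].

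**Lemma 8.** *If $d\ge2$ and $\log\Delta\ge d^{100}$, then $R\ge(\log\Delta)^{d/4}$.*

*Proof.* Let $\lambda_1\le\dots\le\lambda_{d-1}$ be the successive minima of the logarithmic unit lattice in the sup norm. If all conjugates of $u^2$ lie in $(\frac12,2)$, then $|N(u^2-1)|<1$, so $u=\pm1$. Hence $\lambda_1>1/3$.

Put $j=\lceil d/2\rceil$. Any $j$ independent units generate $K$, because proper subfields have smaller unit rank. So $K$ has a basis consisting of monomials of degree less than $d$ in units realizing the first $j$ minima. Hadamard's inequality gives $\Delta\le d^de^{2d^2\lambda_j}$, whence $\lambda_j\ge\log\Delta/(4d^2)$.

Since $d-j\ge d/3$, Minkowski's second theorem gives
$$R\ge d^{-d}\prod_i\lambda_i\ge(3d)^{-d}\Big(\frac{\log\Delta}{4d^2}\Big)^{d/3}\ge(\log\Delta)^{d/4}.\qquad∎$$

## 5. Lines in the dual lattice

Put
$$L^*=\{w\in V:\operatorname{Tr}B(w,L)\subset\mathbb Z\},\qquad \mathfrak n^*=(4\mathfrak{Dnd}^2)^{-1},\qquad |w|=N(Q(w)/\mathfrak n^*).$$

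Locally, let $G$ be a Gram matrix of $\nu^{-1}B$ on $L_{\mathfrak p}$. It is integral with even diagonal, and $\det G=2\delta$, where $\delta$ generates $\mathfrak D_{\mathfrak p}$. In a suitable basis, the Gram matrix of $\frac12B$ on $L^*_{\mathfrak p}$ is $\operatorname{adj}G$ times a generator of $\mathfrak n^*_{\mathfrak p}$.

We have $\operatorname{adj}\operatorname{adj}G=2\delta G$ and $\det\operatorname{adj}G=4\delta^2$. So the Gram determinants, with respect to $\frac12B$, of one, two and three vectors of $L^*$ lie respectively in
$$\mathfrak n^*,\qquad 4\mathfrak D(\mathfrak n^*)^2,\qquad 4\mathfrak D^2(\mathfrak n^*)^3 .$$

For a $K$-line $\ell\subset V$, write $\ell\cap L^*=\mathfrak cw_0$, and define its *height* as $h(\ell)=N(\mathfrak c^2Q(w_0)/\mathfrak n^*)$. Then $h(\ell)\ge1$, and for $u>1/2$,
$$\sum_{w\in(\ell\cap L^*\setminus0)/U}|w|^{-u}=h(\ell)^{-u}\zeta(2u,[\mathfrak c^{-1}]).\tag{6}$$

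Let $\ell^{(i)}$ be a unit vector along $\ell$ in the Euclidean space obtained from $(V,Q)$ at the $i$-th real place. Taking norms of Gram determinants shows that independent lines of height at most $x$ satisfy
$$x^2\prod_i|\ell_1^{(i)}\wedge\ell_2^{(i)}|^2\ge4^dD,\qquad x^3\prod_i|\ell_1^{(i)}\wedge\ell_2^{(i)}\wedge\ell_3^{(i)}|^2\ge4^dD^2.\tag{7}$$

The next proof uses the determinant method of Bombieri and Pila [BP] at one real place, and averaging at all the others.

**Lemma 9.** *The number of lines of height at most $x$ is*
$$\ll d^3\Big(1+\frac{x}{4^dD^{1/2}}+\frac{x^{3/2}}{18^{d/2}D}+\frac{x^{7/4}}{4^d18^{d/4}D}\Big).$$

*Proof.* Define $r>0$ by $r^2=\min(1,\,c\,18^{d/2}Dx^{-3/2})$, where $c>0$ is a small absolute constant. Cover the real projective plane at the first place by $O(r^{-2})$ sets of angular diameter at most $r$. Suppose one of these sets contains exactly $m\ge1$ of our lines.

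*Some $K$-plane contains more than $m/(4d)$ of these lines.* Suppose not, and choose three of the lines independently and uniformly at random. They are linearly dependent with probability at most $1/(2d)$.

For independent, identically distributed unit vectors in $\mathbb R^3$, expanding the determinant gives
$$\mathbb E|u_1\wedge u_2\wedge u_3|^2=6\det\mathbb E(u_1u_1^{T})\le\frac6{27}=\frac29,$$
because $\mathbb E(u_1u_1^T)$ is positive semidefinite of trace $1$. After conditioning on linear independence, the expectation at each place is at most $\frac29(1-\frac1{2d})^{-1}$. At the first place the squared determinant is always $O(r^4)$.

Take logarithms in the second inequality of (7), take the conditional expectation, and apply Jensen's inequality at each place $i\ge2$. This gives $4^dD^2\ll x^3r^4(2/9)^d$, which is false when $c$ is small enough.

*A $K$-plane contains $O(d+d^2rx\,4^{-d}D^{-1/2})$ of these lines.* Suppose it contains $m'\ge d+1$ of them. Then some $d+1$ of them have mutual angles $O(rd/m')$ at the first place.

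At any other place, let their angles within the plane be $\phi_0,\dots,\phi_d$. Hadamard's inequality for the Vandermonde determinant of the numbers $e^{2\sqrt{-1}\phi_a}$ gives
$$\prod_{a\ne b}|2\sin(\phi_a-\phi_b)|\le(d+1)^{d+1}.$$
So the geometric mean of these sines is at most $\frac12(d+1)^{1/d}$. Taking the geometric mean of the first inequality of (7) over all pairs, we get
$$2^dD^{1/2}\ll x\cdot\frac{rd}{m'}\cdot2^{-d}d,$$
as required.

The two statements give $m\ll d^3(1+rx\,4^{-d}D^{-1/2})$. Multiplying by $r^{-2}$ proves the lemma. ∎

## 6. An upper bound for the number of vectors

From now on $L$ is reduced and $\operatorname{ex}(L)\le k$. Let $\mathcal A$ be its set of primes of type A. Let $\mathcal H$ be the subgroup of the class group that they generate, and put $F=F_{\mathcal H}$.

In each class of $\mathcal H$ choose an ideal $\mathfrak a$ that is a product of primes in $\mathcal A$, with repetitions allowed. The lattices $\mathfrak aL$ are reduced and have the same $\mathcal A$, the same $\mathfrak D$ and the same heights $h(\ell)$ as $L$. By Lemma 2, $\operatorname{ex}(\mathfrak aL)\le k$.

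We write $\operatorname{Avg}$ for the average of a quantity attached to $L$ as $L$ is replaced by these lattices. This replaces $\mathfrak n$ by $\mathfrak a^2\mathfrak n$ and $L^*$ by $\mathfrak a^{-1}L^*$. So for $2u\ge\sigma$, equation (6) gives
$$\operatorname{Avg}\sum_{w\in(\ell\cap L^*\setminus0)/U}|w|^{-u}\le\rho F\,h(\ell)^{-u}.\tag{8}$$

Let $M\ge1$ be a parameter, and put
$$\eta=0.215,\qquad C_L=\frac{D\Delta^2}{\pi^{2d}},\qquad X=\frac{(\eta e^{-3/2})^dC_L}{M^2},\qquad \mathcal N=\frac{\rho X}{\sqrt\Delta}.$$
Here $\mathcal N$ is the expected number of totally positive $\alpha\in\mathfrak n$ with $\|\alpha\|\le X$, counted modulo $U^2$. Let $\mathcal V$ be the number of $U$-orbits of nonzero $v\in L$ with $\|Q(v)\|\le X$.

**Proposition 10.**
$$\frac{\operatorname{Avg}\mathcal V}{\mathcal N}\lesssim\frac{0.99^d}M+FM^{2\varepsilon}\Big(6.3^d+\frac{6.9^dM^2}D+\frac{5.9^dM^{5/2}}D\Big).$$

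*Proof.* **The functional equation.** For $\Re s>3/2$ put
$$Z(s)=\sum_{v\in(L\setminus0)/U}\|Q(v)\|^{-s},\qquad Z^*(s)=\sum_{w\in(L^*\setminus0)/U}|w|^{-s}.$$
For $y\in\mathbb R_{>0}^d$ let $\theta_L(y)=\sum_{v\in L}e^{-2\pi\operatorname{Tr}(yQ(v))}$. Poisson summation gives
$$\theta_L(y)=\big(2^dD\Delta^3N\mathfrak n^3\big)^{-1/2}(Ny)^{-3/2}\theta_{L^*}(1/y).$$

The integral of $(\theta_L(y)-1)(Ny)^s\prod dy_i/y_i$ over $\mathbb R_{>0}^d/U^2$ equals $2(2\pi)^{-ds}\Gamma(s)^d(N\mathfrak n)^{-s}Z(s)$. The norm-one part of this quotient has volume $\rho$. Splitting the integral at $Ny=1$, as in Hecke's argument, gives the meromorphic continuation and the equation
$$\Gamma(s)^dZ(s)=\frac{(2\sqrt\pi)^d}{\sqrt\Delta}\,C_L^{1-s}\,\Gamma(\tfrac32-s)^dZ^*(\tfrac32-s).\tag{9}$$
This function has exactly two poles, both simple. Its residue at $0$ is $-\rho/2$, and its residue at $3/2$ is $\frac\rho2(2\sqrt\pi)^d(\Delta C_L)^{-1/2}$.

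**The weight.** Put $b=2+2\varepsilon$, and define $W$ by
$$\widetilde W(s)=\frac1{(s+1)^2}\Big(\frac{\Gamma(s)}{\Gamma(s+b)}\Big)^d .$$
Thus $W$ is the multiplicative convolution of $x\log(1/x)1_{x<1}$ with $d$ copies of $(1-x)_+^{b-1}/\Gamma(b)$. It is nonnegative and nonincreasing.

We have $\widetilde W(1)\approx2^{-d}$. Differentiating $\log\widetilde W$ at $1$ shows that, under the probability measure $W(x)dx/\widetilde W(1)$, the variable $\log x$ has mean $-\frac32d+O(\sqrt d)$ and variance $O(d)$.

By Chebyshev's inequality, at least half of the mass lies in an interval $[x_0,x_1]$ with $x_0\approx x_1\approx e^{-3d/2}$. By monotonicity, $x_0W(x_0)\gtrsim2^{-d}$. Put $T=X/x_0$ and $Y=T/C_L$, so that $Y\approx\eta^d/M^2$. Then
$$\mathcal V\lesssim\frac{2^dX}{T}\sum_{v\in(L\setminus0)/U}W\Big(\frac{\|Q(v)\|}T\Big).$$

The sum equals $\frac1{2\pi i}\int_{\Re s=2}Z(s)\widetilde W(s)T^sds$. Move the contour to $\Re s=-\frac14-\varepsilon$, apply (9), and discard the negative residue at $0$. We obtain
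$$\frac{\mathcal V}{\mathcal N}\lesssim(4\sqrt\pi)^d\Big(\frac{Y^{1/2}}{\Gamma(7/2)^d}+\frac1\rho\sum_{w\in(L^*\setminus0)/U}\big|J(|w|)\big|\Big),\tag{10}$$
where
$$J(x)=\frac1{2\pi i}\int_{\Re z=7/4+\varepsilon}\Big(\frac{\Gamma(z)}{\Gamma(\frac72+2\varepsilon-z)}\Big)^d\frac{Y^{1/2-z}x^{-z}}{(\frac52-z)^2}\,dz .$$
The first term of (10) is $\approx(\frac{32}{15}\sqrt\eta)^d/M$, and $\frac{32}{15}\sqrt\eta<0.99$.

**The dual sum.** For $a>0$ we have
$$\frac{|\Gamma(a+it)|^2}{\Gamma(a)^2}=\prod_{n\ge0}\Big(1+\frac{t^2}{(a+n)^2}\Big)^{-1},\tag{11}$$
and this increases with $a$. For $\frac12\le u\le\frac74$ we may therefore move the contour in $J$ to $\Re z=u+\varepsilon$ and bound the gamma quotient by its value on the real axis. This gives
$$|J(x)|\lesssim\Big(\frac{\Gamma(u)\,\eta^{1/2-u}}{\Gamma(\frac72-u)}\Big)^dM^{2u-1+2\varepsilon}x^{-u-\varepsilon}.\tag{12}$$

By Lemma 9, for each $j\ge0$ there is a row of the following table such that the number of lines with $2^j\le h(\ell)<2^{j+1}$ is $\lesssim A_u2^{ju}$. The last column lists
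$$B_u=A_u\Big(\frac{4\sqrt\pi\,\Gamma(u)\,\eta^{1/2-u}}{\Gamma(\frac72-u)}\Big)^dM^{2u-1}.$$

| $u$ | $A_u$ | $B_u$ |
|---|---|---|
| $1/2$ | $1$ | $(2\pi)^d\le6.3^d$ |
| $1$ | $4^{-d}D^{-1/2}$ | $\big(\frac4{3\sqrt\eta}\big)^dM/\sqrt D\le2.9^dM/\sqrt D$ |
| $3/2$ | $18^{-d/2}D^{-1}$ | $\big(\frac{2\pi}{\eta\sqrt{18}}\big)^dM^2/D\le6.9^dM^2/D$ |
| $7/4$ | $4^{-d}18^{-d/4}D^{-1}$ | $\big(\frac{\sqrt\pi}{\eta^{5/4}18^{1/4}}\big)^dM^{5/2}/D\le5.9^dM^{5/2}/D$ |

Apply (12) with that value of $u$, and then (8) with exponent $u+\varepsilon$. The lines in this range contribute $\lesssim2^{-j\varepsilon}FM^{2\varepsilon}B_u$ to the average of (10).

Now sum over $j$, using $\sum_j2^{-j\varepsilon}\ll\sqrt d$. The bound in the second row is at most the geometric mean of those in the first and third rows, so it can be omitted. ∎

## 7. A lower bound for the number of represented elements

Call a totally positive $\alpha\in\mathfrak n$ *admissible* if, for every $\mathfrak p\in\mathcal A$,
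$$\operatorname{ord}_{\mathfrak p}(\alpha\mathfrak n^{-1})\in\begin{cases}\{0,2,4\}&\text{if }N\mathfrak p=2,\\ \{0\}&\text{if }N\mathfrak p>2.\end{cases}$$
Admissible elements are represented by every $L_{\mathfrak p}$. Let $\mathcal U$ be the number of admissible $\alpha$ with $\|\alpha\|\le X$, counted modulo $U^2$.

Let $\mathfrak E$ be the product of the primes in $\mathcal A$, with those of norm $2$ raised to the fifth power. Let $\lambda$ be the Liouville function on ideals. The indicator function of admissibility is the sum of $\lambda(\mathfrak e)$ over the common divisors $\mathfrak e$ of $\mathfrak E$ and $\alpha\mathfrak n^{-1}$.

Let $E$ be the number of divisors of $\mathfrak E$, and define $P$ by $P^{-1}=\sum_{\mathfrak e\mid\mathfrak E}\lambda(\mathfrak e)/N\mathfrak e$. Writing $q=N\mathfrak p$, we have
$$P=\prod_{\mathfrak p\in\mathcal A}p_q,\qquad E=\prod_{\mathfrak p\in\mathcal A}e_q,\qquad (p_q,e_q)=\begin{cases}(32/21,\ 6)&\text{if }q=2,\\ (q/(q-1),\ 2)&\text{if }q>2.\end{cases}$$

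**Proposition 11.**
$$\frac1P\lesssim\frac{\operatorname{Avg}\mathcal U}{\mathcal N}+FM^{2\varepsilon}\,\frac{216^dEM^2}{D\Delta}.$$

*Proof.* For a fractional ideal $\mathfrak b$, let $\zeta_+(s,\mathfrak b)$ be the sum of $N(\alpha\mathfrak b^{-1})^{-s}$ over the totally positive $\alpha\in\mathfrak b$ modulo $U^2$. There are $[U^+:U^2]\le2^d$ sign characters $\chi$ that are trivial on $U$. By orthogonality,
$$\zeta_+(s,\mathfrak b)=\sum_\chi\zeta_\chi(s,\mathfrak b),\qquad \zeta_\chi(s,\mathfrak b)=\sum_{\alpha\in(\mathfrak b\setminus0)/U}\chi(\alpha)N(\alpha\mathfrak b^{-1})^{-s}.$$
The only pole of $\zeta_+$ is a simple pole at $s=1$, with residue $\rho/\sqrt\Delta$.

Hecke's functional equation says that, up to a constant of modulus one,
$$\zeta_\chi(s,\mathfrak b)=\Delta^{1/2-s}\,\zeta_\chi(1-s,(\mathfrak{bd})^{-1})\prod_{i=1}^d2(2\pi)^{s-1}\Gamma(1-s)\,\tau_i(\pi s/2),$$
where each $\tau_i$ is $\sin$ or $\cos$.

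We have $\cosh^2(\pi t/2)=\prod_{n\ge0}(1+t^2/a_n^2)$, where $(a_n)=(1,1,3,3,5,5,\dots)$. Since $a_n\le\sigma+n$ and $\Gamma(\sigma)\le1$, comparison with (11) gives
$$|\Gamma(\sigma+it)|^2\cosh^2\frac{\pi t}2\le\exp\Big(t^2\sum_{n\ge0}\Big(\frac1{a_n^2}-\frac1{(\sigma+n)^2}\Big)\Big)\le e^{0.9t^2}.$$
In the last step, the sum is at most $\pi^2/4-\pi^2/(6\sigma^2)<0.9$. Consequently
$$|\zeta_+(-\varepsilon+it,\mathfrak b)|\le(2/\pi)^de^{0.45dt^2}\Delta^{1/2+\varepsilon}\zeta(\sigma,[\mathfrak{bd}]).\tag{13}$$

Now take
$$W_1(x)=\frac{e^{-(\log x)^2/(2d)}}{x\sqrt{2\pi d}}\Big(2-\frac{(\log x)^2}d\Big),\qquad \widetilde W_1(s)=\big(1-d(s-1)^2\big)e^{d(s-1)^2/2}.$$
This function is positive only for $|\log x|<\sqrt{2d}$, and there it is $\lesssim1$. Put $X'=Xe^{-\sqrt{2d}}\approx X$. The sum of $W_1(\|\alpha\|/X')$ over the admissible $\alpha$ modulo $U^2$ is then $\lesssim\mathcal U$. This sum equals
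$$\sum_{\mathfrak e\mid\mathfrak E}\frac{\lambda(\mathfrak e)}{2\pi i}\int_{\Re s=2}\zeta_+(s,\mathfrak{en})\widetilde W_1(s)\Big(\frac{X'}{N\mathfrak e}\Big)^sds .$$

Move the contour to $\Re s=-\varepsilon$. The residues add up to $\rho X'/(P\sqrt\Delta)\approx\mathcal N/P$. Since $N\mathfrak e\le16^dD$, we have $(\Delta N\mathfrak e/X')^\varepsilon\lesssim M^{2\varepsilon}$. By (13), the remaining integrals have total absolute value
$$\lesssim(2\sqrt e/\pi)^d\sqrt\Delta\,M^{2\varepsilon}\sum_{\mathfrak e\mid\mathfrak E}\zeta(\sigma,[\mathfrak{end}]).$$

In the average over the lattices $\mathfrak aL$, the class of $\mathfrak a^2$ is uniformly distributed in $\mathcal H^2$. The exponents of $\mathfrak e$ are independent and uniform modulo $2$, so the class of $\mathfrak e$ is uniformly distributed in $\mathcal H/\mathcal H^2$. Hence the class of $\mathfrak{ea}^2$ is uniformly distributed in $\mathcal H$, and the last sum has average at most $E\rho F$.

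Divide by $\mathcal N$, and note that
$$(2\sqrt e/\pi)^d\,\frac\Delta X=\Big(\frac{2\pi e^2}\eta\Big)^d\frac{M^2}{D\Delta},\qquad \frac{2\pi e^2}\eta<216.\qquad∎$$

Put $\kappa=2^d$ if $\mathcal A$ is empty, and $\kappa=1$ otherwise.

**Lemma 12.**
$$\frac{\mathcal U}{\mathcal N}\lesssim\frac{\mathcal V}{\mathcal N}+\frac{2.1^d\kappa M}{\rho D^{0.49}}.$$

*Proof.* At most $\mathcal V$ of the classes counted by $\mathcal U$ are represented by $L$. For the others, write $\alpha\mathfrak n^{-1}=\mathfrak{sb}^2$ with $\mathfrak s$ squarefree. Since $N\mathfrak b\le X^{1/2}$, there are at most $\zeta_K(\sigma)X^{\sigma/2}$ choices of $\mathfrak b$.

If the spinor genus represents $\alpha$, then $\alpha$ lies in one of at most $k$ square classes. The square class and $\mathfrak b$ determine $\alpha$ modulo $U^2$.

If the spinor genus does not represent $\alpha$, Lemma 3 shows that $\mathcal A$ is empty and that $\mathfrak s$ is determined by $\mathfrak D$. Then $\mathfrak b$ leaves at most $2^d$ choices of $\alpha$ modulo $U^2$.

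So $\mathcal U\le\mathcal V+(k+1)\kappa\,\zeta_K(\sigma)X^{\sigma/2}$. By (5),
$$\frac{\zeta_K(\sigma)X^{\sigma/2}}{\mathcal N}\lesssim\frac{\Delta^{1-\varepsilon}X^{-(1-\varepsilon)/2}}{\beta^d\rho}\lesssim\Big(\frac{\pi e^{3/4}}{\beta\sqrt\eta}\Big)^d\frac{M}{\rho D^{0.49}}.$$
The constant in parentheses is less than $2.1$. ∎

## 8. Proof of Theorem 1

By Corollary 6 and Hermite's theorem, it suffices to bound $\Delta$. We may assume that $d\ge2$ and, by Lemma 2, that $L$ is reduced. Propositions 10 and 11 and Lemma 12 give, for every $M\ge1$,
$$\frac1P\lesssim\frac{0.99^d}M+FM^{2\varepsilon}\Big(6.3^d+\frac{6.9^dM^2}D+\frac{5.9^dM^{5/2}}D+\frac{216^dEM^2}{D\Delta}\Big)+\frac{2.1^d\kappa M}{\rho D^{0.49}}.\tag{14}$$

Put $\mathcal L=\max(\log\Delta,d^{100})$. By Proposition 5, $|\mathcal A|\ll\log D\ll\mathcal L$. So the primes of norm greater than $\mathcal L$ contribute a bounded factor to $P$. Mertens' theorem then gives
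$$P\ll\prod_{p\le\mathcal L}(1-1/p)^{-d}\le(C\log\mathcal L)^d.\tag{15}$$

**Case 1: $\log\Delta\ge d^{100}$.** By Lemma 8, $\rho\ge\mathcal L^{d/4}$. Hence
$$F\le\frac{\zeta_K(\sigma)}\rho\le\frac{(101\sqrt d)^d}{\mathcal L^{d/4}}\le101^d\mathcal L^{-d/5}.$$
Also $E\le3^dD$. Take $M=\mathcal L^{d/20}$. Then (14) gives $1/P\le C^d\mathcal L^{-d/20}$. Together with (15), this yields $\mathcal L^{1/20}\ll\log\mathcal L$. So $\mathcal L=\log\Delta$ is bounded.

**Case 2: $\log\Delta<d^{100}$.** It suffices to bound $d$. Take $M=P$. By (15), $M^\varepsilon\approx1$.

Put $g_2=2$, $g_3=\sqrt3$, and $g_q=q/(q-1)$ for $q\ge4$. Then (4) implies
$$F\lesssim\beta^{-d}\prod_{\mathfrak p\in\mathcal A}g_q^{-1}.\tag{16}$$
To check this, we consider three ranges of $q$.

* For $q=2,3$ we have $\log q/(q^\sigma-1)=\log g_q+O(\varepsilon)$, and there are at most $2d$ such primes.
* For $4\le q\le e^{\sqrt d}$ we have $q^\sigma\le1.011q$, so $\log q/(q^\sigma-1)\ge1/(q-1)\ge\log g_q$.
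* The product of $g_q$ over the remaining primes of $\mathcal A$ is at most $\exp(O(d^{100}e^{-\sqrt d}))\ll1$.

Put $m_2=4$, $m_3=3$, and $m_q=1$ for $q\ge4$. All products below run over $\mathfrak p\in\mathcal A$. We have $D\ge\prod q$. By (5), we also have $\Delta\gtrsim\beta^{2d}\prod m_q$ and $\rho\gtrsim\beta^d$.

Multiply (14) by $P$, and insert these bounds and (16). We get
$$\begin{aligned}1\lesssim0.99^d+\beta^{-d}\Big[\;&6.3^d\prod\frac{p_q}{g_q}+6.9^d\prod\frac{p_q^3}{qg_q}+5.9^d\prod\frac{p_q^{7/2}}{qg_q}\\&+\Big(\frac{216}{\beta^2}\Big)^d\prod\frac{e_qp_q^3}{qg_qm_q}+2.1^d\kappa\prod\frac{p_q^2}{q^{0.49}}\Big].\end{aligned}$$
The local factors have the following upper bounds.

| | $\dfrac{p_q}{g_q}$ | $\dfrac{p_q^3}{qg_q}$ | $\dfrac{p_q^{7/2}}{qg_q}$ | $\dfrac{e_qp_q^3}{qg_qm_q}$ | $\dfrac{p_q^2}{q^{0.49}}$ |
|---|---|---|---|---|---|
| $q=2$ | 0.77 | 0.89 | 1.10 | 1.33 | 1.66 |
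| $q=3$ | 0.87 | 0.65 | 0.80 | 0.44 | 1.32 |
| $q\ge4$ | 1 | 0.45 | 0.52 | 0.89 | 0.91 |

There are at most $d$ primes of each norm. Also $216/\beta^2<4.26$, and $\kappa=1$ unless the products are empty. So the five terms in the bracket are at most
$$6.3^d,\qquad6.9^d,\qquad6.5^d,\qquad5.7^d,\qquad4.7^d$$
respectively. Since $6.9/\beta<0.99$, we conclude that
$$1\le e^{Cd^{2/3}}\,0.99^d .$$
Thus $d$ is bounded, and so is $\Delta<\exp(d^{100})$. This completes the proof. ∎

## References

[BEHH] J. W. Benham, A. G. Earnest, J. S. Hsia, D. C. Hung, *Spinor regular positive ternary quadratic forms*, J. London Math. Soc. 42 (1990).

[BP] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989).

[CE] W. K. Chan, A. G. Earnest, *Discriminant bounds for spinor regular ternary quadratic lattices*, J. London Math. Soc. 69 (2004).

[CI] W. K. Chan, M. I. Icaza, *Positive definite almost regular ternary quadratic forms over totally real number fields*, Bull. London Math. Soc. 40 (2008).

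[EH] A. G. Earnest, A. Haensch, *Completeness of the list of spinor regular ternary quadratic forms*, arXiv:1711.05811.

[He] Z. He, *Local information of ADC quadratic lattices over algebraic number fields*, arXiv:2601.05585.

[JKS] W. C. Jagy, I. Kaplansky, A. Schiemann, *There are 913 regular ternary forms*, Mathematika 44 (1997).

[KKOY] V. Kala, S. D. Kominers, M. Oller, P. Yatsyna, *Kitaoka's Conjecture on universal quadratic forms is true*, arXiv:2611.37744.

[KL] M. Kirschmer, D. Lorch, *Ternary quadratic forms over number fields with small class number*, J. Number Theory 161 (2016).

[Kn] M. Kneser, *Darstellungsmaße indefiniter quadratischer Formen*, Math. Z. 77 (1961).

[KP] V. Kala, D. Park, *Regular quadratic lattices are rare over real quadratic fields*, arXiv:2611.27574.

[KY] V. Kala, P. Yatsyna, *On Kitaoka's conjecture and lifting problem for universal quadratic forms*, Bull. London Math. Soc. 55 (2023).

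[O] O. T. O'Meara, *Introduction to Quadratic Forms*, Springer, 1963.

[P] H. Pfeuffer, *Einklassige Geschlechter totalpositiver quadratischer Formen in totalreellen algebraischen Zahlkörpern*, J. Number Theory 3 (1971).

[S] J. H. Silverman, *An inequality relating the regulator and the discriminant of a number field*, J. Number Theory 19 (1984).

[SP] R. Schulze-Pillot, *Darstellung durch Spinorgeschlechter ternärer quadratischer Formen*, J. Number Theory 12 (1980).

[W] G. L. Watson, *Some problems in the theory of numbers*, Ph.D. thesis, University College London, 1953.

[Z] R. Zimmert, *Ideale kleiner Norm in Idealklassen und eine Regulatorabschätzung*, Invent. Math. 62 (1981).
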